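# STEADY EULER FLOWS WITHOUT CLOSED STREAMLINES ON SPHERES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $n\ge 11$ be congruent to $3$ modulo $4$. We construct a smooth Riemannian metric on the standard sphere $S^n$ and a divergence free unit vector field whose trajectories are geodesics, none of them closed. This field is a steady solution of the Euler equations, so the Seifert conjecture for ideal fluids fails on these spheres. We obtain it by cutting the sphere along hypersurfaces into pieces acted on by different tori. The field commutes with a second, everywhere independent field, so these spheres have rank at least two.

2020 *Mathematics Subject Classification.* 37C27, 35Q31, 57R25, 57S15.

## 0. Introduction

Let $M$ be a closed Riemannian manifold. A vector field $X$ on $M$ is a *steady Euler flow* if
$$\nabla_XX=-\operatorname{grad}P,\qquad \operatorname{div}X=0$$
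for some function $P$, the pressure. The trajectories of $X$ are called streamlines. The hydrodynamical version of Seifert's problem [Se] asks whether a nowhere vanishing steady Euler flow on a sphere, with an arbitrary metric, must have a closed streamline. We show that the answer is negative for $S^n$ whenever $n=4k+3\ge11$ (Theorem 4.1 and Corollary 4.2). In our examples the pressure is constant, so the streamlines form a foliation of the sphere by non-closed geodesics.

For general vector fields, counterexamples were found by Wilson [Wi] on odd spheres of dimension at least five, and smooth ones by K. Kuperberg [Ku] on $S^3$. Hamiltonian counterexamples also exist, see Ginzburg [Gi]. All of these insert a plug into a given flow. Plugs are not available for fields whose trajectories are geodesics, by Sullivan's criterion [Su], nor for steady Euler flows, by the work of Peralta-Salas, Rechtman and Torres de Lizaur [PRT].

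For Euler flows on $S^3$ the known results are positive. Etnyre and Ghrist [EG] found a closed streamline in the real analytic case. Hutchings and Taubes [HT] and Rechtman [Re] did so for volume preserving geodesible fields. In odd dimensions greater than three, Cardona [Ca] constructed aperiodic fields parallel to their curl, but these are not Euler flows. Irrational subflows of locally free torus actions give aperiodic Euler flows on manifolds such as $S^3\times S^3$. They give none on spheres, since by Borel's formula [Bo] every torus action on a sphere has an orbit of dimension at most one. To our knowledge, no aperiodic Euler flow was known on any sphere.

We get around Borel's formula by letting different tori act on different parts of the sphere, as in the $T$-structures of Cheeger and Gromov [CG]. We start with a linear action of the $3$-torus on a ball and attach handles which arrange the circle orbits of the boundary into circle bundles over $2$-tori. On such bundles closed trajectories are easy to destroy. We then cancel the topology of these handles by further handles, which are equivariant only for various $2$-dimensional subtori. Building a contractible equivariant complex and thickening it to a ball is a classical method for actions of a single group [FR], [Ol]. The new ingredient is the complex of Section 3.2, which uses three subtori at once. The decomposition of the sphere is obtained in Section 3 and the flow in Section 4.

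The construction also produces a second vector field. Recall that the *rank* of a manifold, introduced by Milnor, is the maximal number of commuting and everywhere independent vector fields on it. Lima [Li] proved that $S^3$ has rank one. It follows from Theorem 4.1 that the spheres above have rank at least two.

Our flows are $C^\infty$, and the metrics are not claimed to be round. We do not decide the Seifert problem for Euler flows on $S^7$, where our surgery lacks room, nor on $S^{4k+1}$, where no second independent field exists.

## 1. Some properties of geodesible vector fields

All manifolds, actions and forms are $C^\infty$. An element of the Lie algebra of a torus and the vector field it generates are denoted by the same letter. The facts collected in this section are standard.

**Definition 1.1.** Let $X$ be a vector field on an oriented manifold. A pair consisting of a $1$-form $\alpha$ and a positive volume form $\mu$ is *adapted* to $X$ if
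$$\alpha(X)=1,\qquad \iota_Xd\alpha=0,\qquad L_X\mu=0 .$$

**Proposition 1.2.** *If $X$ has an adapted pair and the dimension is at least two, then there is a Riemannian metric for which $|X|=1$, $\nabla_XX=0$ and $\operatorname{div}X=0$.*

*Proof.* Take a metric for which $X$ is a unit field orthogonal to $\ker\alpha$. Rescale it on $\ker\alpha$ so that its volume form is $\mu$. Then $\operatorname{div}X=0$ and $X^\flat=\alpha$. Hence
$$(\nabla_XX)^\flat=\iota_Xd\alpha+\tfrac12d|X|^2=0.\qquad\square$$

**Lemma 1.3.** *Let a torus act on a compact oriented manifold $V$, and let $\xi$ be an element of its Lie algebra which vanishes nowhere on $V$.*

(a) *Every invariant pair $(\alpha,\mu)$ with $\alpha(\xi)=1$ is adapted to $\xi$.*

(b) *Every germ of such a pair along $\partial V$ extends to such a pair on $V$.*

*Proof.* Part (a) follows from $\iota_\xi d\alpha=L_\xi\alpha-d(\alpha(\xi))$. For (b), an invariant metric gives the pair consisting of $\xi^\flat/|\xi|^2$ and the Riemannian volume. Glue it to the given pair by an invariant partition of unity. $\square$

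## 2. Free cells and free handles

From now on $T=\mathbf R^3/\mathbf Z^3$. Homology has integer coefficients, and corners are smoothed equivariantly. A map is *$3$-connected* if it is bijective on $\pi_i$ for $i\le2$ and surjective on $\pi_3$.

Let $K$ be a torus. A *free $K$-cell of index $d$* is $K\times D^d$. It is attached to a $K$-space $Z$ along an equivariant map $K\times S^{d-1}\to Z$, which is the same as an ordinary map $S^{d-1}\to Z$. Homotopic maps give spaces which are $K$-homotopy equivalent relative to $Z$. A *free $K$-handle of index $d$* is the product of such a cell with a disc on which $K$ acts trivially. A handle decomposition of $K$ divides it into ordinary handles of index at most $d+\dim K$.

If $Z$ is a $K$-space with a fixed base point, then $\widetilde H_*(Z)$ is a module over the exterior algebra $H_*(K)$, and equivariant maps induce homomorphisms of modules. Write $G_+$ for a space $G$ with a disjoint base point, and put $\Sigma^dG_+=G_+\wedge S^d$. We use the following facts, for $d\ge1$.

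(1) The module $\widetilde H_*(\Sigma^dK_+)$ is free on one generator of degree $d$.

(2) Based $K$-maps $\Sigma^dK_+\to Z$ correspond to based maps $S^d\to Z$.

(3) The space $\Sigma^dK_+$ is homotopy equivalent to a wedge of spheres. So all its reduced homology classes are spherical.

The next lemma realizes cells by handles attached within a prescribed part of the boundary.

**Lemma 2.1.** *Let a $2$-torus $K$ act on a compact parallelizable manifold $W$ of dimension $n+1\ge12$. Let $U\subset\partial W$ be a compact invariant $n$-dimensional submanifold on which $K$ acts freely, and suppose that $U\to W$ is $3$-connected. Let $Z$ be obtained from $W$ by attaching successively finitely many free $K$-cells of indices $2$, $3$, $4$, those of indices $2$ and $3$ being attached to $W$ itself.*

*Then $Z$ is homotopy equivalent, relative to $W$, to a manifold obtained from $W$ by attaching free $K$-handles of the same indices, all the corresponding surgeries taking place in the interior of $U$.*

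*Proof.* Suppose that some of the cells have been realized, up to $K$-homotopy equivalence relative to $W$, by a manifold $W'$. Let $U'\subset\partial W'$ be the result of the surgeries on $U$. Let $C$ be the union of a collar of $U$ in $W$ with the attached handles. The next cell is given by a map $\varphi\colon S^{d-1}\to W'$, with $d\le4$.

Since $U\to W$ is $3$-connected, $W'$ is obtained from $C$, up to homotopy, by attaching cells of dimension at least $4$. Turning the handles upside down, we obtain $C$ from a collar of $U'$ by attaching ordinary handles of index at least $n+1-6\ge6$. Hence $U'\to W'$ is $3$-connected, and we may deform $\varphi$ into the interior of $U'$.

The manifold $U'/K$ has dimension $n-2\ge9$. By general position and homotopy lifting we may assume that $\varphi$ projects to an embedding in $U'/K$. The normal bundle $\nu$ of this embedding is stably isomorphic to $\varphi^*TW'$. For $d\le3$ the latter bundle is trivial because $\varphi$ is homotopic to a map into $W$. For $d=4$ it is trivial because every vector bundle over $S^3$ is. As the rank $n-1-d$ of $\nu$ exceeds $d-1$, the bundle $\nu$ is trivial.

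The preimage in $U'$ of a tubular neighbourhood is therefore $K\times S^{d-1}\times D^{n-1-d}$, with $\varphi$ the inclusion of $\{1\}\times S^{d-1}\times\{0\}$. We attach the next handle there. $\square$

We shall need several disjoint regions $U$.

**Lemma 2.2.** *Let $T$ act on a closed connected manifold $V$ of dimension $n\ge11$, and suppose that the fixed set of every nontrivial subgroup has codimension at least $4$. Then for every $p$ there are disjoint compact invariant $n$-dimensional submanifolds $U_1,\dots,U_p$ of $V$, on which $T$ acts freely, such that each inclusion $U_j\to V$ is $3$-connected.*

*Proof.* Let $O$ be the union of the free orbits. There are finitely many isotropy groups, so $V\setminus O$ is a finite union of closed submanifolds of codimension at least $4$. By transversality $O\to V$ is $3$-connected.

By [Il], $V/T$ is a finite polyhedron in which $O/T$ is the complement of a subpolyhedron. So $O/T$ is homotopy equivalent to a finite simplicial complex, whose $3$-skeleton $\Gamma$ gives a $3$-connected map $\Gamma\to O/T$. Since $\dim O/T\ge8$, the map from $p$ disjoint copies of $\Gamma$ is homotopic to an embedding. Take disjoint smooth regular neighbourhoods [Hi] of these copies and let $U_j$ be their preimages in $O$. The homotopy sequences of the principal bundles show that $U_j\to O$ is $3$-connected. $\square$

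## 3. Cutting the sphere

Fix $n=4k+3$ with $k\ge2$.

**3.1. Basic idea.** We let $T$ act linearly on $S^n$ so that the circle orbits fill $k+1$ disjoint $3$-spheres.

(i) On each of these spheres the orbits form a Hopf fibration over $S^2$. One equivariant handle, attached to the ball $D^{n+1}$, changes the base into a $2$-torus. It also adds a summand $S^1\vee S^2$ to the homotopy type of the ball.

(ii) We kill this summand with two free $T$-cells and with free cells of three different $2$-dimensional subtori.

(iii) We realize the cells of different subtori by handles in disjoint regions of the boundary. The resulting manifold is again a ball.

We begin with (ii).

**3.2. Local case.** Let $w$ be a primitive character of $T$ and let $B=\ker w$. Write $T=A\times B$ and $B=B_1\times B_2$, where $A,B_1,B_2$ are circles, with classes $a,b_1,b_2\in H_1(T)$. Put
$$K_0=B,\qquad K_1=A\times B_1,\qquad K_2=A\times B_2,$$
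and consider the $T$-space
$$Z(w)=L\vee\Sigma^2T_+\vee\Sigma^2T_+,\qquad L=\Sigma(T/B)_+ .$$
The group $B$ acts trivially on $L$, and $L\simeq S^1\vee S^2$.

**Proposition 3.1.** *For $j=0,1,2$ there are based $K_j$-spaces $P_j$ and based $K_j$-maps $\varphi_j\colon P_j\to Z(w)$ such that:*

(1) *$P_j$ is obtained from its base point by attaching finitely many free $K_j$-cells of indices $1$, $2$, $3$, those of indices $1$ and $2$ being attached to the base point;*

(2) *the mapping cone of $\varphi_0\vee\varphi_1\vee\varphi_2$ is contractible.*

*Proof.* Let $\ell_1,\ell_2$ generate $H_1(L)$ and $H_2(L)$. Let $u_1,u_2$ be the generators, of degree $2$, of the other two summands. Thus
$$\widetilde H_*(Z(w))=\mathbf Z\ell_1\oplus\mathbf Z\ell_2\oplus\Lambda(a,b_1,b_2)u_1\oplus\Lambda(a,b_1,b_2)u_2,$$
and all homogeneous classes are spherical.

For $j=1,2$ let $P_j=\Sigma^2(K_j)_+$, and let $\varphi_j$ be its inclusion in the $j$-th copy of $\Sigma^2T_+$. Then $\varphi_1\vee\varphi_2$ is injective on reduced homology, with image
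$$I=\Lambda(a,b_1)u_1\oplus\Lambda(a,b_2)u_2 .$$
The quotient $\widetilde H_*(Z(w))/I$ is free, with basis
$$\ell_1;\quad \ell_2;\quad b_2u_1,\ b_1u_2;\quad b_2au_1,\ b_1au_2,\ b_1b_2u_1,\ b_1b_2u_2;\quad b_1b_2au_1,\ b_1b_2au_2. \tag{3.1}$$

To define $P_0$, let $B=B_1\times B_2$ act on $S^3\times S^3$ by the product of the Hopf actions. Let $G$ be the preimage of $S^2\vee S^2\subset S^2\times S^2$. It is obtained from one orbit $G_0$ by attaching two free $B$-cells of index $2$. So $H_*(G,G_0)$ is a free $\Lambda(b_1,b_2)$-module on generators $e_1,e_2$ of degree $2$. With suitable orientations, $\partial e_j=b_j$ in $H_1(G_0)$.

The boundary map is a module homomorphism up to the usual sign, so it is onto the positive degree part of $H_*(G_0)$. Hence $H_0(G)=\mathbf Z$, and the homology of $G$ in positive degrees is $\ker\partial$. This kernel has the basis
$$b_1e_1,\quad b_2e_2,\quad b_2e_1+b_1e_2,\quad b_1b_2e_1,\quad b_1b_2e_2. \tag{3.2}$$
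We keep the same notation for the suspensions of these classes. Put
$$P_0=\Sigma G_+\vee\Sigma^2B_+ .$$
Its cells have indices $1,3,3$ and $2$, and (1) holds. A basis of $\widetilde H_*(P_0)$ consists of a generator $e_0$ of $H_1(\Sigma G_+)$, the classes (3.2), and the classes $f,b_1f,b_2f,b_1b_2f$, where $f$ generates $H_2(\Sigma^2B_+)$.

On $\Sigma^2B_+$ let $\varphi_0$ be a $B$-map with
$$f\mapsto\ell_2+u_1+u_2 .$$
On $\Sigma G_+$ let $\varphi_0$ be the sum, with respect to the suspension coordinate, of two $B$-maps. The first is
$$\Sigma G_+\longrightarrow S^1\longrightarrow L,$$
where we collapse $G$ to a point and then take a loop generating $\pi_1(L)$, of class $\ell_1$. It is equivariant because $B$ acts trivially on $L$. The second is
$$\Sigma G_+\longrightarrow\Sigma(G/G_0)=\Sigma^3B_+\vee\Sigma^3B_+\longrightarrow Z(w),$$
where the last arrow is a $B$-map with
$$e_1\mapsto au_2+b_1u_1,\qquad e_2\mapsto au_1 .$$

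Since $b_1$ and $b_2$ annihilate $\ell_2$, the images of the basis of $\widetilde H_*(P_0)$ are, modulo $I$ and up to sign, as follows.

| degree | class | image |
|---|---|---|
| 1 | $e_0$ | $\ell_1$ |
| 2 | $f$ | $\ell_2$ |
| 3 | $b_1f$ | $b_1u_2$ |
| 3 | $b_2f$ | $b_2u_1$ |
| 4 | $b_1e_1$ | $b_1au_2$ |
| 4 | $b_2e_2$ | $b_2au_1$ |
| 4 | $b_2e_1+b_1e_2$ | $b_1b_2u_1$ |
| 4 | $b_1b_2f$ | $b_1b_2u_1+b_1b_2u_2$ |
| 5 | $b_1b_2e_1$ | $b_1b_2au_2$ |
| 5 | $b_1b_2e_2$ | $b_1b_2au_1$ |

By (3.1), these images form a basis of $\widetilde H_*(Z(w))/I$. Hence $\varphi_0\vee\varphi_1\vee\varphi_2$ is an isomorphism on homology, and its cone is acyclic. The suspension of a point of $G_0$ is mapped to a generator of $\pi_1(Z(w))=\pi_1(L)$. So the cone is also simply connected, and (2) follows from Whitehead's theorem. $\square$

**3.3. Modification of the circle orbits.** Consider the characters
$$w_i=\bigl(1,\ i,\ i(i-1)/2\bigr),\qquad i=0,\dots,k .$$
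They are primitive and pairwise linearly independent. As $k\ge2$, they generate $\mathbf Z^3$. Let $E_i=\mathbf C^2$, with $T$ acting by the scalar character $w_i$, and put
$$E=\bigoplus_iE_i,\qquad E_i'=\bigoplus_{j\ne i}E_j .$$
Then $\dim_{\mathbf R}E=n+1$.

**Lemma 3.2.** *There is a compact $T$-manifold $W$ of dimension $n+1$, built from ordinary handles of index at most $5$, such that:*

(a) *$TW$ is equivariantly isomorphic to $W\times E$;*

(b) *$W$ is $T$-homotopy equivalent to $\bigvee_iZ(w_i)$;*

(c) *the fixed set in $\partial W$ of every nontrivial subgroup has codimension at least $4$;*

(d) *all orbits in $\partial W$ have dimension at least $2$, except on disjoint closed $3$-manifolds $N_0,\dots,N_k$. The circle $T/\ker w_i$ acts freely on $N_i$, with quotient a $2$-torus, and $N_i$ has an invariant tubular neighbourhood $N_i\times D(E_i')$ with the diagonal action.*

*Proof.* Start with the unit ball $D(E)$ and its standard trivialization. The sphere $S(E_i)$ has an invariant neighbourhood $S(E_i)\times D(E_i')$ in $S(E)$, and we take these neighbourhoods disjoint. Choose two disjoint discs in $S(E_i)/T=S^2$ and trivialize the Hopf fibration over them. This gives an equivariant embedding of $(T/\ker w_i)\times\partial D^1\times D^2\times D(E_i')$ in $S(E)$. Along it we attach
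$$(T/\ker w_i)\times D^1\times D^2\times D(E_i'),$$
reflecting one of the two discs, if necessary, to keep the manifold orientable.

To extend the trivialization over this handle, we have to join two $\ker w_i$-equivariant linear automorphisms of $E$ by a path. The group of such automorphisms is the product of $GL(4,\mathbf R)$ with complex linear groups. Its two components are distinguished by orientation, so the path exists.

Next we attach $2(k+1)$ free $T$-handles of index $2$ along small disjoint circles in a slice of a free orbit of $S(E)$, away from the previous handles. For each of them the obstruction to extending the trivialization lies in $\pi_1(SO(n+1))$. We remove it by choosing the normal framing of the circle, since $\pi_1(SO(n-4))\to\pi_1(SO(n+1))$ is onto. Let $W$ be the result. It satisfies (a) and the bound on indices.

Retracting the handles to their cores and collapsing the equivariantly contractible ball $D(E)$ gives (b). A nontrivial subgroup of $T$ acts nontrivially on some $E_i$, because the $w_i$ generate $\mathbf Z^3$. So (c) follows from (a).

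Since the $w_i$ are pairwise independent, the orbits of dimension less than $2$ in $\partial W$ fill the manifolds
$$N_i=\bigl(S(E_i)\setminus\text{two open solid tori}\bigr)\cup\bigl((T/\ker w_i)\times D^1\times\partial D^2\times\{0\}\bigr).$$
The quotient $N_i/T$ is $S^2$ with one orientable handle added, that is, a torus. Finally, $N_i$ is the fixed set of $\ker w_i$ in $\partial W$, so by (a) its normal bundle is $N_i\times E_i'$. This shows (d). $\square$

**3.4. Global construction.**

**Proposition 3.3.** *The standard sphere $S^n$ is a union of compact $n$-dimensional submanifolds $M_0,M_1,\dots,M_p$ with the following properties.*

(1) *The pieces $M_1,\dots,M_p$ are disjoint, and $M_0$ is the closure of their complement.*

(2) *The torus $T$ acts on $M_0$, freely near $\partial M_0$. The orbits have dimension at least $2$, except on interior submanifolds $N_0,\dots,N_k$ as in Lemma 3.2* (d).

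(3) *For each $j\ge1$ there is a $2$-torus $K_j\subset T$ whose action on a collar of $\partial M_j$ in $M_0$ extends to a smooth free action over $M_j$.*

*Proof.* Apply Proposition 3.1 to each summand $Z(w_i)$, and transport the maps to $W$ by Lemma 3.2 (b). After renumbering, we obtain $p=3(k+1)$ subtori $K_j$ and $K_j$-maps $\varphi_j\colon P_j\to W$. Attaching the reduced cones over all the $P_j$ to $W$ gives a contractible space. By Proposition 3.1 (1), the cone over $P_j$ consists of free $K_j$-cells of indices $2,3,4$, and those of indices $2,3$ are attached to $W$ itself.

The handles of $W$ have index at most $5$, so $\partial W\to W$ is $3$-connected. By Lemma 2.2 and Lemma 3.2 (c), there are disjoint compact $T$-invariant regions $U_1,\dots,U_p\subset\partial W$ on which $T$ acts freely, with each $U_j\to W$ $3$-connected. Apply Lemma 2.1, separately for each $j$, to $K_j$, $U_j$ and the mapping cone of $\varphi_j$.

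Since the $U_j$ are disjoint, we may attach all the resulting handles to $W$ at once. Call the result $W'$. The homotopy equivalences of Lemma 2.1 are relative to $W$, so they fit together, and $W'$ is contractible. Its ordinary handles have index at most $6$ and its dimension is at least $12$. Hence $\partial W'$ is simply connected.

A compact contractible smooth manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to a ball [Mi, §9, Proposition A]. So $\partial W'$ is diffeomorphic to $S^n$. We take $M_0=\partial W\setminus\bigcup_j\operatorname{int}U_j$, and for $j\ge1$ we let $M_j$ be the result of the surgeries on $U_j$. $\square$

## 4. Construction of vector fields

Orient $S^n$ and fix the decomposition of Proposition 3.3. Choose $\xi,\zeta\in\mathbf R^3$ whose six coordinates are algebraically independent over $\mathbf Q$. No nonzero character of $T$ vanishes on $\xi$ or on $\zeta$. For any two independent characters $\chi,\chi'$ we have
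$$\chi(\xi)/\chi'(\xi)\notin\mathbf Q,\qquad \chi(\xi)\chi'(\zeta)-\chi'(\xi)\chi(\zeta)\ne0 .$$
Hence:

(4.1) *on every $T$-orbit of dimension at least $2$, the fields $\xi,\zeta$ are independent and $\xi$ has no closed trajectory.*

Choose in $M_0$ disjoint invariant collars $\partial M_j\times[0,1]$ and tubes $N_i\times D(E_i')$. We first define vector fields $X,Y$ and a pair $(\alpha,\mu)$ on these sets.

**4.1. Near the cuts.** Let $s$ be the coordinate on the collar $\partial M_j\times[0,1]$, with $s=0$ on $\partial M_j$. Let $\mathfrak k_j$ be the Lie algebra of $K_j$. Note that $\xi\notin\mathfrak k_j$. So for each nonzero $v\in\mathbf Z^3$, the plane spanned by $\xi$ and $v$ meets $\mathfrak k_j$ in a line. Choose $\xi_j\in\mathfrak k_j$ outside these countably many lines. Then $\xi$ and $\xi_j$ span a plane which contains no nonzero integer vector.

Let $\xi(s)$ run along the segment from $\xi_j$ to $\xi$, and be constant near both ends. Complete $\xi_j$ to a basis $\xi_j,\zeta_j$ of $\mathfrak k_j$. The complement of a line in $\mathbf R^3$ is connected, so there is a path $\zeta(s)$ from $\zeta_j$ to $\zeta$, constant near both ends, such that $\xi(s),\zeta(s)$ are always independent. Put
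$$X=\xi(s),\qquad Y=\zeta(s).$$
These fields are tangent to the levels of $s$, and on each level they are generated by the free action of $T$. Therefore they commute, they are independent, and $X$ has no closed trajectory.

Let $\eta$ be a connection form of the principal $T$-bundle $\partial M_j\to\partial M_j/T$, pulled back to the collar. Choose a linear form $\lambda$ on $\mathbf R^3$ with $\lambda(\xi)=\lambda(\xi_j)=1$, and put $\alpha=\lambda\circ\eta$. Then $\alpha(X)=1$. Moreover $\iota_Xd\alpha=0$, because $d\eta$ is pulled back from $\partial M_j/T$.

Let $\mu$ be any positive $T$-invariant volume form. It is preserved by $X$ and $Y$, which are combinations of generators of the action with invariant coefficients.

**4.2. Near the circle orbits.** Write $z$ for the coordinate on $D(E_i')$, with $|z|\le1$. Let $x,y$ be angular coordinates on the torus $N_i/T$. Let $\theta$ be a connection form of the circle bundle $N_i\to N_i/T$, and let $H$ be the horizontal lift of $\partial_x+\sqrt2\,\partial_y$. We regard $H$ as a $T$-invariant field on $N_i\times D(E_i')$.

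Choose a smooth function $\rho$ of $|z|$ which equals $1$ for $|z|\le\frac12$ and vanishes near $|z|=1$. Put
$$X=\xi+\rho H,\qquad Y=\zeta .$$
These fields commute, since $X$ is $T$-invariant. They preserve $|z|$ and the volume form
$$\mu=\pm\,\theta\wedge dx\wedge dy\wedge\operatorname{vol}_{E_i'} .$$

Where $\rho\ne0$, the field $X$ projects to a nonzero vector of irrational slope on $N_i/T$, while $Y$ is nonzero and projects to zero. So there $X,Y$ are independent and $X$ has no closed trajectory. Where $\rho=0$ we have $z\ne0$, and the same conclusions follow from (4.1).

Let $\xi'$ be the linear field generated by $\xi$ on $E_i'$. It vanishes only at the origin. For $z\ne0$ put
$$\gamma=\frac{\langle\xi'(z),dz\rangle}{|\xi'(z)|^2},$$
where we use the real scalar product. This form is $T$-invariant and $\gamma(\xi)=1$. Choose a smooth function $\sigma$ of $|z|$ which equals $1$ near $0$ and vanishes for $|z|\ge\frac13$, and put
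$$\alpha=(1-\sigma)\gamma+\sigma\,dx .$$

For $|z|<\frac12$ the field $X=\xi+H$ preserves $\gamma$, $dx$ and $\sigma$, and $\gamma(X)=dx(X)=1$. Hence $\alpha(X)=1$ and $\iota_Xd\alpha=L_X\alpha=0$.

For $|z|>\frac13$ we have $\alpha=\gamma$. This form is pulled back from $E_i'\setminus\{0\}$, so $\alpha(X)=\gamma(\xi)=1$ and $\iota_Xd\alpha=\iota_\xi d\gamma=0$. Thus $(\alpha,\mu)$ is adapted to $X$ on the whole tube.

**4.3. Global construction.** On the rest of $M_0$ put $(X,Y)=(\xi,\zeta)$. On $M_j$, $j\ge1$, put $(X,Y)=(\xi_j,\zeta_j)$. These definitions agree with the previous ones near the boundaries of the collars and tubes, so $X$ and $Y$ are smooth. By (4.1), and because $K_j$ acts freely on $M_j$, they are independent on these pieces too, and $X$ has no closed trajectory there. Every piece, collar and tube is invariant under $X$, so $X$ has no closed trajectory on $S^n$.

Near the boundaries of the tubes, and near $s=1$ in the collars, the pair $(\alpha,\mu)$ is $T$-invariant and $\alpha(\xi)=1$. Near $s=0$ it is $K_j$-invariant and $\alpha(\xi_j)=1$. Apply Lemma 1.3 to the rest of $M_0$ and to each $M_j$, slightly enlarged into the adjacent collars and tubes. This extends $(\alpha,\mu)$ to a pair adapted to $X$ on all of $S^n$, with $L_Y\mu=0$. Together with Proposition 1.2, this proves the following.

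**Theorem 4.1.** *Let $n\equiv3\pmod4$ and $n\ge11$. The standard sphere $S^n$ carries a smooth Riemannian metric and smooth divergence free vector fields $X,Y$ such that:*

(1) *$|X|=1$ and $\nabla_XX=0$;*

(2) *$X$ has no closed trajectory;*

(3) *$[X,Y]=0$, and $X,Y$ are linearly independent at every point.*

**4.4. Corollaries.** By (1), the field $X$ solves the Euler equations with constant pressure.

**Corollary 4.2.** *For every $n=4k+3\ge11$ there is a smooth Riemannian metric on $S^n$ which admits a nowhere vanishing steady Euler flow without closed streamlines. The streamlines form a foliation of $S^n$ by geodesics.*

A sphere carries two independent vector fields only if its dimension is congruent to $3$ modulo $4$, see [Ad]. Combining this with [Li] and (3), we obtain the following.

**Corollary 4.3.** *Let $n\ne7$. The sphere $S^n$ admits a smooth locally free action of $\mathbf R^2$ if and only if $n\equiv3\pmod4$ and $n\ne3$.*
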